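\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\wh}{\widehat}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[Parasurface groups]{Parasurface groups and the pronilpotent completion of a surface group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of the strong parafree conjecture for closed orientable surfaces: a finitely generated residually nilpotent group with the nilpotent quotients of a surface group of genus at least two is hyperbolic, has cohomological dimension two, and has the cohomology ring of the surface.
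The main step is to embed every countable subgroup of the pronilpotent completion of a surface group in the completion of a free group, where a recent theorem of Ionin, Ivanov, Kuzminskiy and Mikhailov applies.
It follows that the algebraic closure of a surface group is residually nilpotent, and that the Vogel localization of a surface is aspherical.
\end{abstract}

\maketitle

\section*{Introduction}

In all that follows, $\Sigma$ is a closed oriented surface of genus $g\ge 2$, and $S$ is its fundamental group. Homology has integer coefficients unless others are displayed.

Let $G=\Gamma_1G\supset\Gamma_2G\supset\cdots$ be the lower central series of a group $G$. We write
$$N_kG=G/\Gamma_kG,\qquad \Gamma_\omega G=\bigcap_k\Gamma_kG,\qquad \wh G=\varprojlim_k N_kG.$$
Two groups have the same \emph{nilpotent genus} if their quotients $N_k$ are isomorphic for every $k$. A residually nilpotent group is \emph{parafree} if it has the nilpotent genus of a free group, and we call it \emph{parasurface} if it has the nilpotent genus of $S$.\footnote{The isomorphisms are not required to be compatible, nor to come from a homomorphism.}
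Parasurface groups other than $S$ were constructed by Bou-Rabee \cite{BouRabee}. They also arise in topology: by Stallings' theorem \cite{Stallings}, if $G$ is the fundamental group of a homology cobordism from $\Sigma$ to itself, then $G/\Gamma_\omega G$ is parasurface.

Baumslag asked to what extent the second homology, finite presentability and the solvability of the conjugacy problem are shared by the finitely generated residually nilpotent groups of a given genus \cite[Problems 1, 2 and 4]{Baumslag}.
Bridson and Reid showed that all three can vary within a genus \cite{BR}.
For the genus of a free group, which includes the parafree conjecture, the questions were recently answered positively by Ionin, Ivanov, Kuzminskiy and Mikhailov \cite{IIKM}. They also treat residually torsion-free nilpotent groups with $H_2=0$.
For the genus of a surface group, Morales proved that two-generator subgroups are free \cite{Morales}. To our knowledge, Baumslag's three questions have remained open in this case, and the purpose of this paper is to settle them.

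\subsection*{Parasurface groups}

\begin{thm}\label{thm:para}
Let $G$ be a finitely generated parasurface group.
\begin{itemize}
\item[(i)] $G$ is hyperbolic, locally quasiconvex, virtually compact special and linear over $\Z$. In particular, it is finitely presented and has solvable conjugacy problem.
\item[(ii)] $G$ has a finite classifying space and cohomological dimension two. Its cohomology ring is isomorphic to that of $\Sigma$. In particular, $H_2(G)\simeq\Z$.
\end{itemize}
\end{thm}

The proof allows a free factor at no extra cost, and this is needed for links in thickened surfaces. So we fix $n\ge0$ and set $\Pi=S*F_n$, where $F_n$ is free of rank $n$. Viewing $\Sigma$ as the double of a disk with $g$ holes gives the presentation
\begin{equation}\tag{$*$}\label{eq:pres}
\Pi=\Big\langle x_1,\dots,x_{g+n},\,y_1,\dots,y_g \ \Big|\ \prod_{i=1}^g y_ix_iy_i^{-1}=\prod_{i=1}^g x_i\Big\rangle .
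\end{equation}
Let $F$ be the free group on $x_1,\dots,x_{g+n}$. It is a retract of $\Pi$, so $\wh F$ is a subgroup of $\wh\Pi$. Our main new result is the following.

\begin{thm}\label{thm:embed}
For every countable subgroup $G$ of $\wh\Pi$, there is a retraction $\wh\Pi\to\wh F$ which is injective on $G$.
\end{thm}

Surface groups have long been known to be residually free \cite{Baumslag62}. The usual argument composes a map onto a free group with high powers of a Dehn twist, and generic choices of such twists were used in \cite{BGSS} to embed surface groups in topological groups.
Two difficulties appear in $\wh\Pi$. Its elements are infinite products, and the powers of a Dehn twist do not accumulate in the lower central topology. We replace Dehn twists by automorphisms built from the longitudes of formal string links with very deep Milnor invariants. A leading term computation in the Magnus expansion shows that these automorphisms move any nontrivial element out of the kernel of a fixed retraction.

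\subsection*{Beyond the finite terms of the lower central series}

Say that a group $G$ \emph{has the completion of $\Pi$} if there are isomorphisms $N_kG\to N_k\Pi$, for all $k$, that commute with the projections. When $n=0$ and $G$ is finitely generated, this just means that $G$ has the nilpotent genus of $S$; see Lemma \ref{lem:genus}. Theorem \ref{thm:para} is thus a special case of the next result.

\begin{thm}\label{thm:omega}
Let $G$ be a finitely generated group with the completion of $\Pi$, and let $Q=G/\Gamma_\omega G$.
\begin{itemize}
\item[(i)] $Q$ is hyperbolic, locally quasiconvex, virtually compact special and linear over $\Z$.
\item[(ii)] $Q$ has a finite classifying space, cohomological dimension two, and the cohomology ring of $\Pi$. The map $H_2(G)\to H_2(Q)\simeq\Z$ is onto.
\item[(iii)] $\Gamma_\omega G$ is the normal closure of a finite set, and $[G,\Gamma_\omega G]=\Gamma_\omega G$.
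\end{itemize}
\end{thm}

Levine's algebraic closure \cite{Levine}, the acyclic closure \cite{Sakasai} and the Vogel localization \cite{LeDimet} are the natural targets for invariants of concordance and homology cobordism that may be finer than the nilpotent quotients. We recall their properties in Section \ref{sec:closure}.

\begin{thm}\label{thm:closure}
\begin{itemize}
\item[ ]
\item[(i)] The algebraic closure and the acyclic closure of $\Pi$ embed in $\wh\Pi$. The map from $\Pi$ to either of them is an isomorphism on homology.
\item[(ii)] The Vogel localization of the wedge of $\Sigma$ with $n$ circles is aspherical.
\end{itemize}
\end{thm}

Theorem \ref{thm:omega}~(iii) also provides a finite certificate for infinitely many conditions.

\begin{thm}\label{thm:algo}
There are algorithms which, given a finite presentation of a group $G$, decide
\begin{itemize}
\item[(i)] whether $G$ has the nilpotent genus of $S$;
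\item[(ii)] whether a given homomorphism $\Pi\to G$ induces isomorphisms on all nilpotent quotients.
\end{itemize}
\end{thm}

Section \ref{sec:appli} draws consequences for links in $\Sigma\times[0,1]$ and for homology cylinders over $\Sigma$.

The proof of Theorem \ref{thm:embed} uses only classical results. The other four theorems combine it with Theorem B of the preprint \cite{IIKM}, stated below as Theorem \ref{thm:IIKM}. Their deduction follows the plan used for free groups in Lemma 2.4, Theorem E, Corollary E.1 and Theorem F~(i) of that paper, with the changes required by the nonzero class in $H_2(\Pi)$.

\section{Automorphisms defined by longitudes}\label{sec:long}

We first fix some conventions, then construct the automorphisms of $\wh\Pi$ used in the proof of Theorem \ref{thm:embed}.

\subsection{Conventions}\label{sec:conv}

We set $[u,v]=uvu^{-1}v^{-1}$, and denote by $\wh G_k$ the kernel of $\wh G\to N_kG$.
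A homomorphism $G\to\wh H$ sends $\Gamma_kG$ into $\wh H_k$. It therefore induces maps $N_kG\to N_kH$ and a map $\wh G\to\wh H$, for which we keep the same name.

Two standard facts are used repeatedly. A homomorphism to a nilpotent group is onto as soon as it is onto on abelianizations. A surjection between isomorphic finitely generated nilpotent groups is an isomorphism (the Hopf property).

A homomorphism is \emph{$2$-connected} if it is bijective on $H_1$ and onto on $H_2$. By \cite{Stallings}, such a map induces isomorphisms on all nilpotent quotients. This rests on the natural exact sequence
\begin{equation}\label{eq:five}
H_2(G)\longrightarrow H_2(G/K)\longrightarrow K/[G,K]\longrightarrow 0,
\end{equation}
valid for every normal subgroup $K$ of $G$ contained in $\Gamma_2G$.

Let $F_g\subset F$ be generated by $x_1,\dots,x_g$. We identify $\Gamma_mF_g/\Gamma_{m+1}F_g$ with the degree $m$ part $L_m$ of the free Lie ring on $X_1,\dots,X_g$, which lies in the free associative ring on these letters. The Magnus expansion $x_i\mapsto 1+X_i$ sends an element of $(\wh{F_g})_m$ with class $\Lambda\in L_m$ to $1+\Lambda+(\textrm{terms of degree}>m)$; see \cite{MKS}.

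\subsection{Longitude systems}

\begin{definition}
A \emph{longitude system} is a tuple $\lambda=(\lambda_1,\dots,\lambda_g)$ of elements of $\wh{F_g}$ such that
$$\prod_{i=1}^g\lambda_ix_i\lambda_i^{-1}=\prod_{i=1}^gx_i .$$
It has \emph{depth} $k$ if all the $\lambda_i$ lie in $(\wh{F_g})_k$.
\end{definition}

This is the relation satisfied by the longitudes of a string link \cite{HL}. By \eqref{eq:pres}, a longitude system defines a retraction
$$f_\lambda:\wh\Pi\longrightarrow\wh F,\qquad x_i\mapsto x_i,\quad y_i\mapsto\lambda_i .$$
We write $f$ for the retraction given by $\lambda=(1,\dots,1)$.

\begin{lemma}\label{lem:theta}
Let $\lambda$ be a longitude system of depth $k\ge2$. There is an automorphism $\theta_\lambda$ of $\wh\Pi$ which preserves the subgroups $\wh\Pi_m$, fixes every $x_i$, induces the identity on $N_k\Pi$, and satisfies $f\circ\theta_\lambda=f_\lambda$.
\end{lemma}

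\begin{proof}
Let $\iota:\wh{F_g}\to\wh\Pi$ be given by $\iota(x_i)=y_ix_iy_i^{-1}$. Set $\theta_\lambda(x_i)=x_i$ and $\theta_\lambda(y_i)=\iota(\lambda_i)y_i$. This respects \eqref{eq:pres}, since
$$\prod_{i=1}^g\theta_\lambda(y_i)\,x_i\,\theta_\lambda(y_i)^{-1}=\iota\Big(\prod_{i=1}^g\lambda_ix_i\lambda_i^{-1}\Big)=\iota\Big(\prod_{i=1}^gx_i\Big)=\prod_{i=1}^gx_i .$$
As $\iota(\lambda_i)\in\wh\Pi_k$, the map $\theta_\lambda$ induces the identity on $N_k\Pi$, hence on the abelianization. It is then onto on each $N_m\Pi$, and bijective by the Hopf property.
Finally, $f\circ\iota$ is the identity of $\wh{F_g}$, so $f\theta_\lambda(y_i)=\lambda_i$.
\end{proof}

The next lemma is familiar from the realization of Milnor invariants \cite{Orr,HL}.

\begin{lemma}\label{lem:real}
Let $\Lambda_1,\dots,\Lambda_g\in L_m$ satisfy $\sum_i[\Lambda_i,X_i]=0$. There is a longitude system $\lambda$ of depth $m$ such that $\lambda_i$ has class $\Lambda_i$ for each $i$.
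\end{lemma}

\begin{proof}
Pick $\lambda_i\in\Gamma_mF_g$ with class $\Lambda_i$, and consider the defect
$$\varepsilon=\Big(\prod_i\lambda_ix_i\lambda_i^{-1}\Big)\Big(\prod_ix_i\Big)^{-1}.$$
It lies in $\Gamma_{m+1}F_g$ with class $\sum_i[\Lambda_i,X_i]=0$, so it lies in $\Gamma_{m+2}F_g$.

Suppose that $\varepsilon\in\Gamma_{k+1}F_g$ with $k>m$. Replacing each $\lambda_i$ by $u_i\lambda_i$, where $u_i\in\Gamma_kF_g$ has class $U_i$, adds $\sum_i[U_i,X_i]$ to the class of $\varepsilon$. Every element of $L_{k+1}$ has this form, so we can arrange that $\varepsilon\in\Gamma_{k+2}F_g$. The successive corrections converge in $\wh{F_g}$.
\end{proof}

\subsection{A family of deep longitudes}

Write $D(u)=[X_1,u]$. For $N\ge1$, define elements of $L_{2N+1}$ by
\begin{equation}\label{eq:Lambda}
\begin{aligned}
\Lambda_i&=D^{2N}X_i\qquad(2\le i\le g),\\
\Lambda_1&=-\sum_{i=2}^g\ \sum_{j=0}^{N-1}(-1)^j\,[D^jX_i,\,D^{2N-1-j}X_i].
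\end{aligned}
\end{equation}
They correspond to the Milnor invariants $\mu(1\cdots1ii)$, as in Milnor's generalizations of the Whitehead link \cite{Milnor}. The hypothesis $g\ge2$ enters here.

We order the monomials of a given length lexicographically, with $X_1>X_2>\cdots>X_{g+n}$. The \emph{leading monomial} of a nonzero homogeneous polynomial is the largest one that occurs in it. The leading monomial of a product is the product of the leading monomials.

\begin{lemma}\label{lem:Lambda}
The elements \eqref{eq:Lambda} satisfy $\sum_i[\Lambda_i,X_i]=0$. The leading monomial of $\Lambda_1$ is $X_1^{2N-1}X_2X_2$, and that of $\Lambda_i$ is $X_1^{2N}X_i$ for $i\ge2$.
\end{lemma}

\begin{proof}
Fix $i\ge2$ and set $c_j=[D^jX_i,D^{2N-j}X_i]$. Then $D[D^jX_i,D^{2N-1-j}X_i]=c_j+c_{j+1}$. Since $c_N=0$, we have
$$\sum_{j=0}^{N-1}(-1)^j(c_j+c_{j+1})=c_0=[X_i,\Lambda_i].$$
Summing over $i$ gives $[X_1,\Lambda_1]=-\sum_{i\ge2}[X_i,\Lambda_i]$, which is the first assertion.

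The leading monomial of $D^jX_i$ is $X_1^jX_i$. For $j\le N-1$, that of $[D^jX_i,D^{2N-1-j}X_i]$ is therefore $X_1^{2N-1-j}X_iX_1^jX_i$. These monomials are pairwise distinct, and the largest is obtained for $j=0$ and $i=2$.
\end{proof}

\section{The embedding theorem}\label{sec:embed}

In this section we show that the retractions given by \eqref{eq:Lambda} detect every nontrivial element of $\wh\Pi$, and deduce Theorem \ref{thm:embed}.

\subsection{Reduced words}

Let $I$ be the augmentation ideal of $\Z\Pi$, and let $\Z[[\Pi]]=\varprojlim\Z\Pi/I^k$. Since $\Gamma_k\Pi\subset1+I^k$, there is a natural multiplicative map $\wh\Pi\to\Z[[\Pi]]$.

This map is injective. Indeed, the relator of \eqref{eq:pres} is congruent to $\prod_i[y_i,x_i]$ modulo the third term of the lower central series, and this class is not a proper multiple. By Labute's theorem on one-relator groups \cite{Labute}, the groups $N_k\Pi$ are then torsion-free. By Jennings' theorem \cite{Jennings}, every element of $\Pi\cap(1+I^k)$ has a nontrivial power in $\Gamma_k\Pi$. Hence $\Pi\cap(1+I^k)=\Gamma_k\Pi$.

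Set $X_i=x_i-1$ and $Y_i=y_i-1$. A word in these letters is \emph{reduced} if it does not contain $X_1Y_1$ as a subword of consecutive letters.

\begin{lemma}\label{lem:span}
Every element of $\Z[[\Pi]]$ is the sum of a series $\sum_wc_ww$, where $c_w\in\Z$ and $w$ runs over the reduced words.
\end{lemma}

\begin{proof}
It suffices to show that the reduced words of length $d$ span $I^d/I^{d+1}$. The set of all words of length $d$ does so. The relation in \eqref{eq:pres} gives
$$X_1Y_1\equiv Y_1X_1+\sum_{i=2}^g(Y_iX_i-X_iY_i)\quad\textrm{mod }I^3 .$$
Take a lexicographic order in which $X_1$ is the largest letter. Modulo $I^{d+1}$, a non-reduced word of length $d$ is then a combination of smaller words of length $d$, and we conclude by induction.
\end{proof}

Let $\sigma_N$ be the substitution on words which fixes each $X_i$, and replaces $Y_i$ by the leading monomial of $\Lambda_i$.

\begin{lemma}\label{lem:decode}
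The substitution $\sigma_N$ is injective on the set of reduced words of length less than $2N-1$.
\end{lemma}

\begin{proof}
Let $w$ be such a word. It is a power of $X_1$ if and only if $\sigma_N(w)$ is, and then $\sigma_N(w)=w$. Otherwise, write $w=X_1^a\,\ell\,w'$, where $\ell$ is a letter other than $X_1$. We have $a<2N-1$, and $a=0$ if $\ell=Y_1$ because $w$ is reduced. By Lemma \ref{lem:Lambda},
$$\sigma_N(w)=\begin{cases}
X_1^{a}X_i\,\sigma_N(w') & \textrm{if $\ell=X_i$ with $i\ge2$,}\\
X_1^{2N-1}X_2X_2\,\sigma_N(w') & \textrm{if $\ell=Y_1$,}\\
X_1^{2N+a}X_i\,\sigma_N(w') & \textrm{if $\ell=Y_i$ with $i\ge2$.}
\end{cases}$$
The initial run of letters $X_1$ in $\sigma_N(w)$ has length less than, equal to, or greater than $2N-1$ in these three cases respectively. So $\sigma_N(w)$ determines $a$, $\ell$ and $\sigma_N(w')$, and the result follows by induction on the length.
\end{proof}

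\subsection{Detecting one element}

\begin{proposition}\label{prop:detect}
Let $u\in\wh\Pi$ be nontrivial, and let $k\ge2$. There is a longitude system $\lambda$ of depth $k$ such that $f_\lambda(u)\ne1$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:span}, we can write $u-1=\sum_wc_ww$ in $\Z[[\Pi]]$, with $w$ reduced. As $u-1\neq0$, some $c_w$ is nonzero.
Say that a word has \emph{type} $(d,e)$ if it contains $d$ letters $X_i$ and $e$ letters $Y_i$. Among the words with $c_w\ne0$, consider those with the least $e$, and among these, those with the least $d$. They form a finite nonempty set $W$ of words of one type $(d,e)$.

Choose $N$ such that $2N-1>d+e$ and $m:=2N+1\ge k$. By Lemmas \ref{lem:real} and \ref{lem:Lambda}, there is a longitude system $\lambda$ of depth $m$ whose classes are the elements \eqref{eq:Lambda}.
Followed by the Magnus expansion, $f_\lambda$ induces a continuous ring homomorphism
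$$\Z[[\Pi]]\longrightarrow\Z\langle\!\langle X_1,\dots,X_{g+n}\rangle\!\rangle,\qquad X_i\mapsto X_i,\quad Y_i\mapsto\Lambda_i+(\textrm{degree}>m).$$
A word of type $(d',e')$ is sent to a series with no term of degree less than $d'+me'$.

Let $w\notin W$ be a word of type $(d',e')$ with $c_w\neq0$. Either $e'=e$ and $d'>d$, or $e'>e$. Since $m>d$, we have $d'+me'>d+me$ in both cases. The part of degree $d+me$ in the Magnus expansion of $f_\lambda(u)-1$ is therefore
$$\sum_{w\in W}c_w\,w(X,\Lambda),$$
where $w(X,\Lambda)$ is obtained from $w$ by substituting $\Lambda_i$ for $Y_i$.
The leading monomial of $w(X,\Lambda)$ is $\sigma_N(w)$. By Lemma \ref{lem:decode} these monomials are pairwise distinct for $w\in W$, so the largest of them does not cancel. Hence $f_\lambda(u)\ne1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:embed}}

We may assume that $G\neq1$. Let $u_1,u_2,\dots$ be a sequence listing all its nontrivial elements. We construct automorphisms $\Theta_j$ of $\wh\Pi$ and an increasing sequence of integers $k_j$, starting from $\Theta_0=\mathrm{Id}$ and $k_0=2$.

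Given $\Theta_{j-1}$ and $k_{j-1}$, apply Proposition \ref{prop:detect} to the nontrivial element $\Theta_{j-1}(u_j)$. We get a longitude system $\lambda$ of depth $k_{j-1}$ with $f_\lambda\Theta_{j-1}(u_j)\ne1$. Set $\Theta_j=\theta_\lambda\circ\Theta_{j-1}$. By Lemma \ref{lem:theta}, we have $f\Theta_j(u_j)\ne1$, and
$$f\Theta_j(v)\equiv f\Theta_{j-1}(v)\quad\textrm{mod }\wh F_{k_{j-1}}\qquad\textrm{for all }v\in\wh\Pi .$$
Choose $k_j>k_{j-1}$ such that $f\Theta_j(u_j)\notin\wh F_{k_j}$.

The homomorphisms $f\Theta_j$ converge pointwise to a homomorphism $h:\wh\Pi\to\wh F$, which agrees with $f\Theta_j$ modulo $\wh F_{k_j}$. In particular $h(u_j)\ne1$ for every $j$, so $h$ is injective on $G$. Since $h$ fixes the $x_i$ and sends $\wh\Pi_m$ into $\wh F_m$ for all $m$, it is the identity on $\wh F$.\qed

\begin{remark}
Theorem \ref{thm:embed} is false for $g=1$, since nontrivial elements of $\wh F$ have cyclic centralizers \cite[Lem.~2.1]{IIKM}.
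\end{remark}

\section{Groups with the nilpotent quotients of a surface group}\label{sec:homology}

We now prove Theorems \ref{thm:para} and \ref{thm:omega}. The external input is the following.

\begin{theorem}[{\cite[Thm.~B]{IIKM}}]\label{thm:IIKM}
Let $Q$ be a nontrivial finitely generated subgroup of the pronilpotent completion of a free group.
\begin{itemize}
\item[(i)] For every prime $p$, there is a normal subgroup $U$ of $p$-power index in $Q$ and an exact sequence $1\to K\to U\to\Z\to1$ with $K$ free, possibly of infinite rank.
\item[(ii)] $Q$ is hyperbolic, locally quasiconvex, virtually compact special and linear over $\Z$. It is finitely presented, has a finite classifying space, and has cohomological dimension at most two.
\end{itemize}
\end{theorem}

By Theorem \ref{thm:embed}, we obtain at once:

\begin{corollary}\label{cor:sub}
The conclusions of Theorem \ref{thm:IIKM} hold for every nontrivial finitely generated subgroup of $\wh\Pi$.
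\end{corollary}

\subsection{The class of the surface}\label{sec:class}

For any group $A$, the sequence \eqref{eq:five} with $K=\Gamma_2A$ shows that the image of
$$H_2(A)\longrightarrow H_2(N_2A)=\textstyle\bigwedge^2H_1(A)$$
is the kernel of the commutator map $\bigwedge^2H_1(A)\to\Gamma_2A/\Gamma_3A$. It thus depends only on $N_3A$.
For $A=\Pi$, the group $H_2(\Pi)\simeq\Z$ is generated by $[\Sigma]$, which maps up to sign to
$$\Omega=\sum_{i=1}^gx_i\wedge y_i .$$
This element is nonzero and is not a proper multiple.

\begin{lemma}\label{lem:genus}
Let $G$ be a finitely generated group with $N_3G\simeq N_3S$. Assume that $G$ has the nilpotent genus of $S$, or that $H_2(G)$ is cyclic. Then $G$ has the completion of $S$.
\end{lemma}

\begin{proof}
Let $\rho$ be the relator of \eqref{eq:pres}, with $n=0$. Lift to $a_i,b_i\in G$ the images of $x_i,y_i$ under an isomorphism $N_3S\to N_3G$. Then $\rho(a,b)\in\Gamma_3G$.

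Suppose that $\rho(a,b)\in\Gamma_{k+1}G$ with $k\ge2$. Replacing $a_i,b_i$ by $u_ia_i,v_ib_i$, with $u_i,v_i\in\Gamma_kG$, multiplies $\rho(a,b)$ by $\prod_i[v_i,a_i][b_i,u_i]$ modulo $\Gamma_{k+2}G$. The $a_i$ and $b_i$ generate $H_1(G)$, so every element of $\Gamma_{k+1}G/\Gamma_{k+2}G$ has this form. We can thus arrange that $\rho(a,b)\in\Gamma_{k+2}G$.
In the limit we obtain a homomorphism $S\to\wh G$. It induces compatible maps $\alpha_k:N_kS\to N_kG$, which are onto because $\alpha_2$ is an isomorphism.

If $G$ has the nilpotent genus of $S$, all the $\alpha_k$ are isomorphisms by the Hopf property.

If $H_2(G)$ is generated by one element $h$, we argue by induction on $k\ge2$. Suppose that $\alpha_k$ is an isomorphism, and use it to identify $H_2(N_kS)$ with $H_2(N_kG)$. By \eqref{eq:five}, the groups $\Gamma_kS/\Gamma_{k+1}S$ and $\Gamma_kG/\Gamma_{k+1}G$ are the quotients of this group by the image $s_k$ of $[\Sigma]$ and by the image $h_k$ of $h$, respectively. The two quotient maps depend only on $N_{k+1}S$ and $N_{k+1}G$, and are compatible with $\alpha_{k+1}$. Hence $s_k=rh_k$ for some integer $r$. Projecting to $\bigwedge^2H_1(S)$ shows that $r$ divides $\Omega$, so $r=\pm1$. The two quotients therefore agree, and $\alpha_{k+1}$ is an isomorphism.
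\end{proof}

\subsection{The Euler characteristic}

Fix a prime $p$. Call a subgroup of a finitely generated group $A$ \emph{$p$-open} if it contains a normal subgroup of $A$ of $p$-power index. A $p$-open subgroup of a $p$-open subgroup is $p$-open, as one sees by intersecting finitely many conjugates. Every $p$-open subgroup contains $\Gamma_kA$ for large $k$.

If $B$ is $p$-open in $A$, then so is $[B,B]B^p$, and hence $H_1(B;\Fp)=H_1(B/\Gamma_kA;\Fp)$ for large $k$. Consequently, for a finitely generated group with the completion of $\Pi$, the $p$-open subgroups correspond bijectively to those of $\Pi$. This correspondence preserves the index and the number $b_1(\,\cdot\,)=\dim H_1(\,\cdot\,;\Fp)$.

\begin{proposition}\label{prop:euler}
Let $Q$ be a finitely generated residually nilpotent group with the completion of $\Pi$. Then $Q$ satisfies the conclusions of Theorem \ref{thm:IIKM}, and $\chi(Q)\le\chi(\Pi)$.
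\end{proposition}

\begin{proof}
The group $Q$ embeds in $\wh Q\simeq\wh\Pi$, so Corollary \ref{cor:sub} applies. Let $U=K\rtimes\langle t\rangle$ be as in Theorem \ref{thm:IIKM}~(i), and let $q$ be its index in $Q$. For $j\ge0$, the subgroup $U_j=K\rtimes\langle t^{p^j}\rangle$ is $p$-open in $Q$, of index $qp^j$.

Since $U$ is finitely generated, $M=H_1(K;\Fp)$ is a finitely generated module over the principal ideal domain $R=\Fp[t^{\pm1}]$. Write $M=R^d\oplus M_0$, with $M_0$ finite dimensional. As $K$ is free, the Wang sequence gives
$$b_1(U_j)=1+\dim\operatorname{coker}(t^{p^j}-1),\qquad \dim H_2(U_j;\Fp)=\dim\ker(t^{p^j}-1),$$
where $t^{p^j}-1$ acts on $M$, and there is no higher homology. It follows that
$$q\,\chi(Q)=\chi(U)=-d\qquad\textrm{and}\qquad b_1(U_j)\le1+p^jd+\dim M_0 .$$

Let $\Pi_j$ be the subgroup of $\Pi$ corresponding to $U_j$. It has index $qp^j$, and a finite classifying space of dimension two. Hence
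$$b_1(U_j)=b_1(\Pi_j)\ge1-\chi(\Pi_j)=1-qp^j\chi(\Pi).$$
Comparing the two estimates as $j\to\infty$ gives $d\ge-q\chi(\Pi)$, that is, $\chi(Q)\le\chi(\Pi)$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:omega} and \ref{thm:para}}

Let $G$ and $Q$ be as in Theorem \ref{thm:omega}. The projection $G\to Q$ is an isomorphism on all nilpotent quotients, so Proposition \ref{prop:euler} applies to $Q$. This proves (i), and shows that $Q$ has a finite classifying space and cohomological dimension at most two.

In particular $H_3(Q;\Fp)=0$ for all primes $p$, so the finitely generated group $H_2(Q)$ is torsion-free. We have $H_1(Q)\simeq H_1(\Pi)$ and $H_2(\Pi)\simeq\Z$, so the inequality $\chi(Q)\le\chi(\Pi)$ says that $H_2(Q)$ has rank at most one.
By Section \ref{sec:class}, both $H_2(G)$ and $H_2(Q)$ have image $\Z\Omega$ in $\bigwedge^2H_1(\Pi)$. Therefore
\begin{equation}\label{eq:H2}
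H_2(Q)\stackrel{\simeq}{\longrightarrow}\Z\Omega\subset\textstyle\bigwedge^2H_1(\Pi),
\end{equation}
and $H_2(G)\to H_2(Q)$ is onto. The cup product on $H^1(Q)$ is dual to the map \eqref{eq:H2}, so $Q$ and $\Pi$ have isomorphic cohomology rings. This proves (ii).

Since $G$ is finitely generated and $Q$ is finitely presented, $\Gamma_\omega G$ is the normal closure of a finite set. The sequence \eqref{eq:five} with $K=\Gamma_\omega G$, together with (ii), gives $\Gamma_\omega G=[G,\Gamma_\omega G]$. This proves (iii).

Finally, let $G$ be a finitely generated parasurface group. It has the completion of $S$ by Lemma \ref{lem:genus}, and $\Gamma_\omega G=1$. Theorem \ref{thm:para} thus follows from Theorem \ref{thm:omega} with $n=0$.\qed

\begin{remark}\label{rem:2conn}
Let $\alpha:\Pi\to G$ induce isomorphisms on all nilpotent quotients, with $G$ finitely generated. By \eqref{eq:H2}, the composite $\Pi\to G/\Gamma_\omega G$ is an isomorphism on homology in all degrees.
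\end{remark}

\section{Closures and algorithms}\label{sec:closure}

\subsection{Proof of Theorem \ref{thm:closure}}

We use the following properties of the acyclic closure $P^{\mathrm{acy}}$ of a finitely presented group $P$; see \cite{Sakasai}.
\begin{itemize}
\item[(a)] It is the direct limit of a sequence $P=P_0\to P_1\to\cdots$ of $2$-connected homomorphisms between finitely presented groups.
\item[(b)] If $A\to B$ is a $2$-connected homomorphism between finitely presented groups, every homomorphism $A\to P^{\mathrm{acy}}$ extends uniquely to $B$.
\end{itemize}
The algebraic closure has the same two properties, with `$2$-connected' replaced by `$2$-connected, with image normally generating the target' \cite{Levine}.

\begin{proof}[Proof of Theorem \ref{thm:closure}~(i)]
Let $C$ be either closure of $\Pi$, written as the limit of groups $P_i$ as in (a). By Stallings' theorem, each $\Pi\to P_i$ induces isomorphisms on all nilpotent quotients. This gives compatible maps $P_i\to\wh\Pi$ with kernels $\Gamma_\omega P_i$, hence a map $C\to\wh\Pi$.

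By Theorem \ref{thm:omega}, the projection $P_i\to Q_i=P_i/\Gamma_\omega P_i$ is a surjective $2$-connected map between finitely presented groups. By (b), the map $P_i\to C$ factors through $Q_i$. So $C\to\wh\Pi$ is injective, and $C$ is the increasing union of the $Q_i$. Each $\Pi\to Q_i$ is a homology isomorphism by Remark \ref{rem:2conn}, hence so is $\Pi\to C$.
\end{proof}

Let $X$ be the wedge of $\Sigma$ with $n$ circles. Its Vogel localization $EX$ is an increasing union of finite connected complexes $X_i\supset X$, with $X_i/X$ contractible. Moreover, for every pair $(B,A)$ of finite connected complexes with $B/A$ contractible, every map $A\to EX$ extends to $B$; see \cite{LeDimet,Levine}.

\begin{proof}[Proof of Theorem \ref{thm:closure}~(ii)]
The inclusion $X\subset X_i$ is a homology equivalence, so $\Pi\to\pi_1X_i$ is $2$-connected. By Theorem \ref{thm:omega}, the group $\pi_1X_i/\Gamma_\omega\pi_1X_i$ has a finite classifying space $B_i$. The natural map $X_i\to B_i$ is onto on fundamental groups, and is a homology equivalence by Remark \ref{rem:2conn}. Its mapping cone is thus simply connected and acyclic, hence contractible.
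The inclusion $X_i\subset EX$ therefore extends over the mapping cylinder, which is aspherical. It follows that $\pi_k(X_i)\to\pi_k(EX)$ vanishes for all $i$ and all $k\ge2$, and so $\pi_k(EX)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:algo}}

For each question, we give one procedure that stops exactly when the answer is negative, and one that stops exactly when it is positive. Running both gives the algorithm.

For the negative answer, we examine the quotients $N_kG$ in turn. One can decide whether two finitely presented nilpotent groups are isomorphic \cite{GS}. One can also decide whether a homomorphism between them is bijective: by the Hopf property, it suffices to test in addition its surjectivity on abelianizations.

For the positive answer, call a finite subset $E$ of $G$ \emph{negligible} if $E\subset[G,\ncl E]$, where $\ncl E$ is the normal closure of $E$. Then $\ncl E\subset\Gamma_\omega G$, so $G$ and $G_E=G/\ncl E$ have the same nilpotent quotients. The negligible sets can be enumerated, by listing the consequences of the defining relations.

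Write $G_E=\Phi/R$, with $\Phi$ free of finite rank and $R$ the normal closure of a finite list of relators. Hopf's formula reads $H_2(G_E)=(R\cap[\Phi,\Phi])/[\Phi,R]$.
The relators generate the abelian group $R/[\Phi,R]$. So a basis of the integer relations among their exponent sum vectors gives an explicit finite generating set of $H_2(G_E)$. The group $[\Phi,R]$ is the normal closure of a known finite set. Hence, if a word $h\in R\cap[\Phi,\Phi]$ generates $H_2(G_E)$, a finite search will confirm it.

For question (i), we check that $N_3G\simeq N_3S$, and search for a negligible set $E$ and a word generating $H_2(G_E)$. If the search succeeds, the answer is positive by Lemma \ref{lem:genus}.

For question (ii), we check that the given map is bijective on $H_1$, and search for a negligible set $E$ such that the image of the relator of \eqref{eq:pres} generates $H_2(G_E)$. If the search succeeds, then $\Pi\to G_E$ is $2$-connected, and the answer is positive by Stallings' theorem.

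Conversely, suppose that the answer to either question is positive. Then $G$ has the completion of $\Pi$ (with $n=0$ in case (i), by Lemma \ref{lem:genus}). Theorem \ref{thm:omega}~(iii) gives a negligible set $E$ with $\ncl E=\Gamma_\omega G$. For this set the search succeeds, by Theorem \ref{thm:omega}~(ii) and Remark \ref{rem:2conn}.\qed

\subsection{Some applications}\label{sec:appli}

We end with two consequences in dimension three.

\subsubsection{Links in a thickened surface}

Let $L$ be an $n$-component link in the interior of $\Sigma\times[0,1]$, and let $G_L$ be the fundamental group of its complement. The group of the trivial link is $\Pi$. We call $L$ \emph{nilpotently trivial} if $G_L$ has the nilpotent genus of $\Pi$. This property is invariant under concordance by Stallings' theorem. It is the counterpart of the vanishing of all Milnor invariants of a link in the $3$-sphere.

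\begin{corollary}
One can decide from a diagram of $L$ whether $L$ is nilpotently trivial. If it is, then the lower central series of $G_L$ stabilizes at $\Gamma_\omega G_L$, and this subgroup is the kernel of $G_L\to G_L^{\mathrm{acy}}$.
\end{corollary}

\begin{proof}
The surface $\Sigma\times\{1\}$ and a choice of meridians define a map $\alpha:\Pi\to G_L$. It is onto on $H_1$, because the meridians normally generate the kernel of $G_L\to S$. So $\alpha$ is onto on all nilpotent quotients. By the Hopf property, $L$ is nilpotently trivial if and only if $\alpha$ is bijective on all of them, which is decidable by Theorem \ref{thm:algo}~(ii).

In that case Theorem \ref{thm:omega} applies to $G_L$. Its part (iii) gives the stabilization. By its part (ii) and property (b), the subgroup $\Gamma_\omega G_L$ dies in $G_L^{\mathrm{acy}}$. Nothing else does, by property (a) and Stallings' theorem.
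\end{proof}

\subsubsection{Homology cylinders over a closed surface}

Let $M$ be a compact oriented $3$-manifold bounded by two copies of $\Sigma$, whose inclusions $i_+$ and $i_-$ are homology equivalences. Fix an arc in $M$ joining the two base points. The maps $i_\pm:S\to\pi_1M$ are $2$-connected. So $i_+^{-1}\circ i_-$ defines an automorphism of each $N_kS$, and also an automorphism of $S^{\mathrm{acy}}$, as in \cite{Sakasai}.

\begin{corollary}
The lower central series of $\pi_1M$ stabilizes at $\Gamma_\omega\pi_1M$. If $M$ acts trivially on $N_kS$ for all $k$, then it acts trivially on $S^{\mathrm{acy}}$. Whether it does so is decidable from a triangulation.
\end{corollary}

\begin{proof}
The group $G=\pi_1M$ has the completion of $S$, so the first assertion is Theorem \ref{thm:omega}~(iii). The action on all $N_kS$ is trivial if and only if $i_+(s)i_-(s)^{-1}\in\Gamma_\omega G$ for each of the $2g$ generators $s$ of $S$. As above, $\Gamma_\omega G$ dies in $G^{\mathrm{acy}}$. So $i_+$ and $i_-$ then agree as maps $S\to G^{\mathrm{acy}}$, and by the uniqueness in (b) they induce the same isomorphism $S^{\mathrm{acy}}\to G^{\mathrm{acy}}$.

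Finally, membership in $\Gamma_\omega G$ is decidable. Indeed, by Theorem \ref{thm:omega}~(iii), an element either survives in some $N_kG$ or lies in the normal closure of a negligible set, and both alternatives can be confirmed by a finite search.
\end{proof}

\end{document}
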